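# The effective Bogomolov conjecture for ordinary abelian varieties over function fields

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Throughout, $K=k(B)$ is the function field of a smooth projective curve $B$ over an algebraically closed field $k$ of characteristic $p>0$. We fix a separable and an algebraic closure $K^s\subset\overline K$. Heights are normalized by giving weight $1$ to every closed point of $B$.

Let $A$ be an abelian variety over $K$ *without isotrivial factor*, i.e. no non-zero abelian subvariety of $A_{\overline K}$ is isogenous to an abelian variety defined over $k$. Let $L$ be an ample symmetric line bundle on $A$. The *essential minimum* $\mu_L(X)$ of a subvariety $X$ is the infimum of the numbers $\theta$ such that the points of Néron–Tate height $\hat h_L\le\theta$ are Zariski dense in $X$.

The geometric Bogomolov conjecture asserts that $\mu_L(X)>0$ unless $X$ is a torsion coset. Gubler developed tropical analytic geometry in [Gu1] and used it in [Gu2] to settle the totally degenerate case. After work of Yamaki [Ya], Gao–Habegger [GH] and Cantat–Gao–Habegger–Xie [CGHX], the conjecture was proved by Xie and Yuan [XY]. Lin, Lu and Yap [LLY] have recently obtained a lower bound which is uniform for subvarieties of bounded degree. Their proof uses ultraproducts and does not say how the bound depends on the degree. For curves in their Jacobians, explicit results are given in [LSW].

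The effective Bogomolov conjecture predicts the true order of magnitude. For $X\ne A$, let $\omega_L(X)$ be the least $n\geq1$ such that a non-zero section of $L^n$ vanishes on $X$. Over number fields, one expects $\mu_L(X)\gg1/\omega_L(X)$ whenever $X$ is not contained in a proper coset (see [DP], [AD]). Galateau [Ga] proved this up to logarithmic factors, under a hypothesis on ordinary primes. We prove the function field version, without any loss, for all ordinary abelian varieties. These include the totally degenerate ones.

We call $X$ *separably generating* if no non-zero invariant $1$-form of $A$ restricts to zero on the smooth locus of $X$. In characteristic zero, this would just mean that $X$ is not contained in a proper coset.

**Theorem 1.1** *Let $A$ be a $g$-dimensional ordinary abelian variety over $K$ without isotrivial factor, and let $L$ be an ample symmetric line bundle on $A$. Let $X\ne A$ be a subvariety defined over $K^s$ and not contained in a proper coset. If $X$ is smooth or separably generating, then*
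$$\mu_L(X)\ \ge\ \frac{c(g)\,p^{-g^2}}{\omega_L(X)}.$$

The constant does not depend on $A$, $L$ or $K$, and the dependence on $\omega_L(X)$ is best possible. The hypothesis on the field of definition is necessary. If $X$ is only defined over $(K^s)^{1/q}$, then the bound holds after division by $q$, and this is again best possible (see §8).

The main step is a gap principle in the sense of Gao–Ge–Kühne [GGK] and [LLY]. We say that $X$ is *incompletely defined* by a line bundle $M$ if $X$ is an irreducible component of the common zero set of those sections of $M$ which vanish on $X$.

**Theorem 1.2** *Let $A$ be a $g$-dimensional ordinary abelian variety over $\overline K$. Let $X$ be a separably generating subvariety, incompletely defined by an ample symmetric line bundle $M$. Let $G$ be the stabilizer group scheme of $X$, and assume that the Faltings height $h(A/G)$ is positive. Then, for every $a\in A$, the set*
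$$\{x\in X\mid \hat h_M(x-a)\le c(g)\,p^{-g}\,h(A/G)\}$$
*lies in a closed subset $W\subset X$ of pure codimension $1$ with $\deg_MW\le C(g)\,p^g\deg_MX$.*

We also obtain a uniform Manin–Mumford theorem. For $M=L^\delta$, the bound has the optimal order $\delta^g$. Over number fields, such a bound with a constant depending on $A$ is due to Galateau and Martínez [GM].

**Theorem 1.3** *Let $A$ be as in Theorem 1.1, and let $Z$ be the common zero set of some sections of an ample symmetric line bundle $M$ on $A_{\overline K}$. Then the torsion points of $Z$ are covered by torsion cosets $T_i\subset Z$ with $\sum_i\deg_MT_i\le C(g,p)\deg_MA$.*

The proofs use neither the Bogomolov conjecture nor the Manin–Mumford conjecture. The idea is as follows. A subvariety with many small points has equations of small height (§3, §4). Hence it contains non-archimedean discs whose radii, averaged over all places, are controlled by the Faltings height of the *ambient* abelian variety (§5). If $X$ has trivial stabilizer, then an iterated Verschiebung maps $X$ birationally into an abelian variety of much smaller Faltings height. The large discs found there lift to $X$, where they violate the Schwarz lemma for $A$ (§6). In §7, we deduce Theorem 1.1 by showing that isogenies defined over $K^s$ cannot make the Faltings height small.

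The method needs an étale Verschiebung. We prove nothing in characteristic zero or for non-ordinary abelian varieties. We do not know whether separable generation is needed for singular $X$.

*Terminology.* Unless a field is specified, varieties, points and sections are taken over $\overline K$. Subvarieties are closed and integral. A subvariety is *defined over* a subfield if it is the base change of a closed subscheme over that field. A *coset* is a translate of an abelian subvariety. We write $c(g)$ and $C(g)$ for effectively computable positive constants which depend only on $g$ and may change between statements. The appendix contains the projective geometry that we need. We put
$$n_0:=4g(2g+1),$$
and all abelian varieties to which we apply results involving $n_0$ have dimension at most $g$.

## 2 Heights and residue classes

In this section, $A$ is any abelian variety over $\overline K$.

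**2.1** Let $v$ range over the extensions to $\overline K$ of the absolute values $e^{-\operatorname{ord}_b}$, $b\in B$. For a finite extension $K'/K$, the set of $v$ above a given place of $K'$ has weight equal to the ramification index divided by $[K':K]$. We write $\int$ for the resulting integral. The product formula reads $\int\log|a|_v=0$ for $a\in\overline K^\times$. For each $v$, we fix a complete algebraically closed extension $\mathbb K_v$ with $|\mathbb K_v^\times|=\mathbb R_{>0}$. Its valuation ring is $\mathbb K_v^\circ$.

If a $\overline K$-vector space carries a norm for every $v$, then the *height* of a non-zero vector is $h(\xi):=\int\log\|\xi\|_v$.

**2.2** The semiabelian model of $A$ induces lattice norms on $\operatorname{Lie}A$, on its dual space $E$ of invariant $1$-forms, and on their exterior powers. Differentials of homomorphisms do not increase these norms. The *Faltings height* $h(A)$ is the height of a generator of $\det\operatorname{Lie}A$. For every basis $(\xi_i)$ of $\operatorname{Lie}A$, we therefore have
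$$h(A)\le\sum_i h(\xi_i).\tag{1}$$
Moreover $h(A)\ge0$, with equality only if $A$ is defined over $k$ ([MB], Chapter XI). We identify all tangent spaces of $A$ with $\operatorname{Lie}A$ by translation.

**2.3** A symmetric line bundle $M$ is rigidified and given its canonical metrics. For a non-zero element $e$ of the fibre at $x$, we have $\int\log\|e\|_v=-\hat h_M(x)$. Global sections are given the supremum norms over $A(\mathbb K_v)$. Then $h(st)\le h(s)+h(t)$ and $h([N]^*s)=h(s)$.

**2.4** Fix $v$. The formal fibre $A_+$ of the semiabelian model at the origin is an open unit polydisc, with formal coordinates $z_1,z_2,\dots$. We transport these coordinates to every *residue class* $x+A_+$. The power series coefficients of an invariant differential form are bounded by its norm. The open unit disc is denoted by $\mathbb D$.

**Lemma 2.5**

(a) *Every analytic map $\gamma:\mathbb D\to A^{\rm an}$ satisfies $\|\gamma'(0)\|_v\le1$.*

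(b) *On every residue class, $M$ has an analytic frame of constant norm $1$.*

**Proof:** We use the Raynaud uniformization $\tilde A\to A^{\rm an}$ (see [BL]). It is a topological covering, and $\tilde A$ is an extension of an abelian variety $\mathcal B$ with good reduction by a torus. Over each formal fibre of $\mathcal B$, this extension is trivial as a formal torsor.

In (a), we may assume $\gamma(0)=0$, and we lift $\gamma$ to $\tilde A$. On a closed subdisc, the projection to $\mathcal B$ extends to a semistable formal model. The special fibre of this model is a connected union of rational curves, so it is contracted. Hence $\mathbb D$ maps to one formal fibre of $\mathcal B$. The torus coordinates of $\gamma$ are then units $u$ on $\mathbb D$ with $u(0)=1$, so $|u-1|<1$. Thus $\gamma(\mathbb D)\subset A_+$, which gives (a).

The pull-back of $M$ to $\tilde A$ comes from a line bundle on $\mathcal B$. Its canonical metric is the pull-back of a formal metric on the smooth model of $\mathcal B$, multiplied by a function which factors through the tropicalization map (see [BL], [Gu3]). A residue class lies over one formal fibre of $\mathcal B$, and the tropicalization map is constant on it. This gives (b). $\square$

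## 3 The Cartier operator

Now $A$ is ordinary of dimension $g$, so the Cartier operator $\mathcal C$ is bijective on $E$. In formal coordinates, every coefficient of $\mathcal C\omega$ is the $p$-th root of a coefficient of $\omega$.

**Lemma 3.1** *There is a basis $\omega_1,\dots,\omega_g$ of $E$ with $\|\omega_i\|_v\le1$ for all $v$. The vectors of the dual basis have height at most $h(A)$. Every non-zero $\alpha\in\Lambda^rE$ satisfies $h(\alpha)\ge-h(A)$.*

**Proof:** Choose a basis with $\mathcal C\omega_i=\omega_i$. By 2.4, $\|\omega_i\|_v\le\|\omega_i\|_v^{1/p}$, which proves the first claim. The form $\eta:=\omega_1\wedge\dots\wedge\omega_g$ has height $-h(A)$, and the dual vectors have norm at most $\|\eta\|_v^{-1}$. Finally, the wedge product of $\alpha$ with suitable $\omega_i$ is a non-zero multiple of $\eta$ of norm at most $\|\alpha\|_v$. $\square$

The next argument is modelled on the use of the Frobenius trace in semipositivity theorems (see [Pa]).

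**Proposition 3.2** *Let $M$ be ample and symmetric, and let $H>h(A)$. Then $H^0(A,M)$ is spanned by sections of height less than $H$.*

**Proof:** We first show that $H^0(A,M^n)$ is spanned by sections of height at most $o(n)$. Choose sections $s_i$ of $M^2$ without common zero, and let $b\geq0$ bound their heights. For $N\ge1$, the sections $[N]^*s_i$ have no common zero, so the section ring of $M$ is finite over the subalgebra which they generate. Hence $H^0(A,M^n)$ is spanned by sections of height at most $bn/N^2+O_N(1)$. As $N$ is arbitrary, the claim follows.

For $q=p^m$, we define a $q^{-1}$-linear map
$$T:H^0(A,M^q)\to H^0(A,M),\qquad \mathcal C^m(s\eta)=T(s)\eta.$$
Since $\mathcal C\eta=\eta$, we have $T(s^q)=s$, and so $T$ is surjective. We compute on the residue class of a point $x\in A(\mathbb K_v)$, using a frame from Lemma 2.5(b). This gives
$$\|T(s)(x)\|_v\,\|\eta\|_v\le(\|s\|_v\|\eta\|_v)^{1/q}.$$
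Thus $h(T(s))\le h(s)/q+h(A)$ whenever $T(s)\neq0$. We apply $T$ to a spanning set as above and let $q\to\infty$. $\square$

**3.3** For a power $q$ of $p$, let $A^{(1/q)}$ be the conjugate of $A$ under the automorphism $a\mapsto a^{1/q}$ of $\overline K$. The iterated Verschiebung $V:A\to A^{(1/q)}$ is an étale isogeny of degree $q^g$. The conjugation divides all valuations by $q$, so
$$h(A^{(1/q)})=h(A)/q.\tag{2}$$

## 4 Equations of small height

**4.1** Let $M$ be very ample and symmetric. Let $Y\subset A$ be a subvariety of codimension $r\ge1$, incompletely defined by $M$. We denote by $\mathfrak m$ the maximal ideal of the local ring of $A$ at the generic point of $Y$.

A subset $S\subset Y$ is called *$n$-dense* with respect to $M$ if every section of $M^n$ which vanishes on $S$ vanishes on $Y$. Then $S$ is also $n'$-dense for $n'\le n$.

**Proposition 4.2** *Assume that $A$ is ordinary with $h(A)>0$, and that $Y$ contains an $n_0$-dense set $S$ of points with $\hat h_M\le\theta$. Then there are $f_1,\dots,f_r\in H^0(A,M^{n_0})$ which vanish on $Y$, generate $\mathfrak m$ and satisfy*
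$$h(f_i)\le8h(A)+3n_0\theta.$$

**Proof:** Choose a rational $H$ with $h(A)<H\le2h(A)$. By Proposition 3.2, the space $U:=H^0(A,M^{n_0})$ has a basis $(s_j)$ with $h(s_j)<H$. We enlarge the numbers $\|s_j\|_v$ above finitely many places to numbers $w_j(v)\in e^{\mathbb Q}$ with $\int\log w_j=H$. Let $h'$ be the height for the norms
$$\Big\|\sum a_js_j\Big\|'_v:=\max_j|a_j|_v\,w_j(v).$$
These norms dominate the supremum norms and come from a vector bundle on a finite cover of $B$. We have $h'(\det U)=H\dim U$, and $h'(f)\ge H$ for every $f\ne0$.

Let $I\subset U$ be the space of sections vanishing on $Y$, and let $\delta$ be its codimension. Its annihilator $I^\perp$ is spanned by evaluations at points of $S$. By 2.3, each evaluation has height at most $n_0\theta$. Therefore
$$h'(\det I)=h'(\det U)+h'(\det I^\perp)\le H\dim U+\delta n_0\theta.$$
The absolute Siegel lemma for function fields [RT] states that, for every $\varepsilon>0$, the space $I$ has a basis $(f_j)$ over $\overline K$ with $\sum h'(f_j)\le h'(\det I)+\varepsilon$. For such a basis,
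$$\sum_j\big(h'(f_j)-H\big)\le\delta(H+n_0\theta)+\varepsilon.$$
All summands are non-negative. For small $\varepsilon$, fewer than $\delta/2$ of them exceed $3(H+n_0\theta)$. The remaining $f_j$ satisfy the required height bound, and they span a subspace of codimension less than $3\delta/2$ in $U$.

If they did not generate $\mathfrak m$, then they would lie in an ideal of colength $2$ between $\mathfrak m^2$ and $\mathfrak m$. This contradicts Corollary A.3(a). Hence $r$ of them generate $\mathfrak m$. $\square$

**4.3** Let $f_1,\dots,f_r$ be any sections of $M^{n_0}$ which vanish on $Y$ and generate $\mathfrak m$. Their *Jacobian*
$$J:=df_1\wedge\dots\wedge df_r\in H^0(Y,\Lambda^rE\otimes M^{rn_0})$$
is non-zero. Near a point where $J\ne0$, the variety $Y$ is smooth and equal to the zero scheme of the $f_i$.

Let $S$ be $2gn_0$-dense, and let $\ell$ be a linear form on $\Lambda^rE$. *If $\ell(J)$ vanishes on $S$, then it vanishes on $Y$.* To see this, choose $t\in H^0(A,M^{n_0})$ which is not zero on $Y$. The expressions $t\,df_i-f_i\,dt$ are globally defined on $A$. Hence $t^r\ell(J)$ is the restriction of a section of $M^{2rn_0}$ on $A$.

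## 5 Analytic discs

We now turn equations into discs. Measuring a germ by its radii of convergence at all places is an idea familiar from algebraization theorems such as [Bo].

**Lemma 5.1** *Let $F=(F_1,\dots,F_r)$ be power series over $\mathbb K_v^\circ$ with $F(0)=0$. Let $\rho>0$ be the largest absolute value of an $r\times r$ minor of $dF(0)$. For every $\xi\in\ker dF(0)$ with $\|\xi\|\le\rho^2$, there is an analytic map $\gamma$ from $\mathbb D$ to the open unit polydisc with $\gamma(0)=0$, $\gamma'(0)=\xi$ and $F\circ\gamma=0$.*

**Proof:** Write $z=(u,w)$ so that the matrix $P:=\frac{\partial F}{\partial w}(0)$ has determinant $\Delta$ with $|\Delta|=\rho$. Then
$$\Delta^{-2}\operatorname{adj}(P)\,F(\Delta^2u',\Delta w')=w'+R(u',w'),$$
where $R$ has coefficients in $\mathbb K_v^\circ$ and contains neither a constant term nor a monomial $w_i'$. The formal implicit function theorem gives a solution $w'(u')$ with coefficients in $\mathbb K_v^\circ$ and without constant term. We put $\gamma(\tau):=\big(\tau\xi_u,\ \Delta w'(\tau\xi_u/\Delta^2)\big)$. $\square$

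**Theorem 5.2** *Let $V:A_1\to A_2$ be an étale isogeny of ordinary abelian varieties with $h(A_2)>0$. Let $X_1\ne A_1$ be a separably generating subvariety such that $X_1+t\ne X_1$ for all non-zero $t\in\ker V$. Assume that $Y:=V(X_1)$ is incompletely defined by a very ample symmetric $M$, and that $Y$ contains a $2gn_0$-dense set $S$ of points with $\hat h_M\le\theta$. Then*
$$h(A_1)\le27g^2\,h(A_2)+12g^2n_0\,\theta.$$

**Proof:** We use $E$, $\omega_i$ and $\eta$ for $A_2$. Choose $f_1,\dots,f_r$ by Proposition 4.2, with Jacobian $J$. Put
$$S':=\{y\in S\mid J(y)\ne0\},\qquad\beta:=8g\,h(A_2)+4gn_0\theta.$$

*Step 1: The spaces $T_yY$, $y\in S'$, span $\operatorname{Lie}A_2$.*

If $\omega\in E$ annihilates them, then $\omega\wedge J$ vanishes on all of $S$. By 4.3, it vanishes on $Y$. Since $V$ is étale, $Y$ is separably generating, and so $\omega=0$.

*Step 2: For $y\in S'$, the space $T_yY$ is spanned by vectors of height at most $\beta+h(A_2)$.*

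Write $J(y)=\alpha\otimes e^r$, where $\alpha\in\Lambda^rE$ and $e$ generates the fibre of $M^{n_0}$ at $y$. On $y+(A_2)_+$, we express the $f_i$ in a frame of norm $1$ and divide them by scalars of absolute value $\|f_i\|_v$. We obtain power series as in Lemma 5.1, with
$$\rho_v=\frac{\|\alpha\|_v\|e\|_v^r}{\prod_i\|f_i\|_v}\le1.$$
Integration gives
$$h(\alpha)-\int\log\rho_v=rn_0\hat h_M(y)+\sum h(f_i)\le\beta.$$
Using $\rho_v\le1$ and Lemma 3.1, we conclude that
$$h(\alpha)\le\beta,\qquad-\int\log\rho_v\le\beta+h(A_2).\tag{3}$$
For a wedge product $\omega_I$ of $\dim Y-1$ of the forms $\omega_i$, we define $\xi_I\in\operatorname{Lie}A_2$ by
$$\omega(\xi_I)\,\eta=\omega\wedge\alpha\wedge\omega_I\qquad(\omega\in E).$$
These vectors span $T_yY$ and satisfy $\|\xi_I\|_v\le\|\alpha\|_v/\|\eta\|_v$. The claim follows from (3).

*Step 3: For $y\in S'$ and $\xi\in T_yY$, we have $\|(dV)^{-1}\xi\|_v\le\rho_v^{-2}\|\xi\|_v$.*

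After scaling over $\mathbb K_v$, we may assume $\|\xi\|_v=\rho_v^2$. Lemma 5.1 gives a disc $\gamma$ through $y$, with tangent vector $\xi$, in the zero set of the $f_i$. This set agrees with $Y$ near $y$. By the identity principle, $\gamma(\mathbb D)\subset Y^{\rm an}$.

The components of $V^{-1}(Y)$ are the distinct translates $X_1+t$, $t\in\ker V$. Since $V^{-1}(Y)$ is smooth above $y$, each of them contains exactly one point above $y$. Pull back the covering $V$ along $\gamma$. A connected component of the result is irreducible, so it maps into a single translate $X_1+t$. It therefore has only one point above $0$, and so it is isomorphic to $\mathbb D$. Thus $\gamma$ lifts to $A_1^{\rm an}$, and Lemma 2.5(a) proves the claim.

By the three steps and (3), $\operatorname{Lie}A_1$ has a basis of vectors of height at most $3(\beta+h(A_2))$. The theorem follows from (1). $\square$

## 6 The gap principle

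**Lemma 6.1** *Let $X\subset A$ be separably generating with stabilizer $G$, and let $\varphi:A\to A_1:=A/G$ be the quotient map. Then $X_1:=X/G$ is separably generating in $A_1$ and has trivial stabilizer. Moreover, $X=\varphi^{-1}(X_1)$ as schemes.*

**Proof:** The last two assertions follow from faithfully flat descent. A subvariety is separably generating if and only if the sum map $X^g\to A$ has surjective differential at a general point. This means that the generic fibre of the sum map is non-empty and geometrically reduced.

The map $A^g\to A_1^g\times_{A_1}A$ given by $\varphi$ and the sum is faithfully flat. Under it, $X^g$ is the inverse image of $X_1^g\times_{A_1}A$. Hence the generic fibre of $X_1^g\times_{A_1}A\to A$ is geometrically reduced. It is a base change of the generic fibre of $X_1^g\to A_1$. $\square$

**Proof of Theorem 1.2:** We may assume that the set in question is non-empty, and we translate one of its points to the origin. We replace $M$ by $M^3$ and use A.1. This changes only the constants. So we may assume that $M$ is very ample, and we have to deal with
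$$S:=\{x\in X\mid\hat h_M(x)\le\theta\}.$$

We keep the notation of Lemma 6.1. Let $q$ be the least power of $p$ with $q\ge54g^2$. Let $V:A_1\to A_2:=A_1^{(1/q)}$ be the Verschiebung. Put $\Phi:=V\circ\varphi$ and $Y:=\Phi(X)$.

The scheme $V^{-1}(Y)$ is reduced and $\varphi$ is flat. Hence $X^+:=\Phi^{-1}(Y)$ is the reduced union of translates $X+t_1,\dots,X+t_\nu$, where $\nu\le q^g\le C(g)p^g$.

*Step 1: Near a general point of $X$, the sections of $M^+:=M^{\nu+2}$ vanishing on $X^+$ have common zero set $X$.*

Let $Z$ be the intersection of all effective divisors which contain $X$ and are algebraically equivalent to $M$. Then $X$ is a component of $Z$.

Suppose that $X\subset Z+t$ for some $t\in A$. For each such divisor $D$, the translate $D+t$ again contains $X$, and hence contains $Z$. Thus $Z\subset Z+t$, and equality follows by noetherianity. So, for every $t$, either $X$ is not contained in $Z+t$ or it is a component of $Z+t$. In both cases, $Z+t\subset X$ near a general point of $X$.

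By A.1, each divisor $\sum_j(D_j+t_j)$, with $D_j$ as above, can be completed to a member of $|M^+|$ by a divisor moving without base points. The resulting members contain $X^+$, and their intersection is $\bigcup_j(Z+t_j)$. This proves the claim.

*Step 2: Descent of the equations to $A_2$.*

Let $\lambda$ be the rational ample class on $A_2$ attached to $\Phi$ and $M^+$ in A.4. It need not be comparable to an integral class, so we first stretch by an integer. For $N$ large and prime to $p$, there is a very ample symmetric $M_2$ on $A_2$ of class $e\lambda$ with $N^2<e\le2N^2$.

Let $X_N$ be a component of $[N]^{-1}(X)$, and put $Y_N:=\Phi(X_N)$. The pull-backs under $[N]$ of the sections from Step 1 vanish on the scheme $\Phi^{-1}(Y_N)$. Their common zero set is $X_N$ near a general point of $X_N$. By Lemma A.5, $Y_N$ is incompletely defined by $M_3:=M_2^{g+1}$.

*Step 3: Application of Theorem 5.2.*

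Put $S_N:=X_N\cap[N]^{-1}(S)$ and $m_0:=2(g+1)(\nu+2)$. The class $m_0[N]^*M-\Phi^*M_3$ is nef, so $\hat h_{M_3}\le m_0\theta$ on $\Phi(S_N)$.

The subvariety $\varphi(X_N)$ is a component of $[N]^{-1}(X_1)$, and hence it is separably generating. If it is stable under $t\in\ker V$, then $Nt$ stabilizes $X_1$. Thus $Nt=0$, and so $t=0$.

If $\Phi(S_N)$ were $2gn_0$-dense in $Y_N$ with respect to $M_3$, then Theorem 5.2 and (2) would give
$$h(A_1)\le\tfrac12h(A_1)+12g^2n_0m_0\theta.$$
This is false for $\theta=c(g)p^{-g}h(A_1)$ with a suitable $c(g)$. Hence some section $s$ of $M_3^{2gn_0}$ vanishes on $\Phi(S_N)$ but not on $Y_N$.

*Step 4: Return to $X$.*

Let $m:=2gn_0m_0+2$. By A.1, we can multiply $\Phi^*s$ by another section to get a section of $[N]^*M^m$ which vanishes on $S_N$ but not on $X_N$.

Let $\Gamma$ be the stabilizer of $X_N$ in $A[N]$. It has order prime to $p$, and it acts on the space of sections vanishing on $S_N$. Hence we may take our section to be an eigenvector. Its zero set $W_N\subset X_N$ is then $\Gamma$-invariant.

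The set $W:=[N](W_N)$ contains $S$ and has pure codimension $1$ in $X$. The group $\Gamma$ acts freely, and $X_N\to X$ has degree $|\Gamma|$. Therefore
$$|\Gamma|\deg_MW\le\deg_{[N]^*M}W_N\le m\deg_{[N]^*M}X_N=m|\Gamma|\deg_MX.$$
As $m\le C(g)p^g$, the theorem follows. $\square$

## 7 Subvarieties defined over the separable closure

In this section, $A$ is as in Theorem 1.1.

**7.1** Put $K_1:=K(A[3])$ if $p\ne3$, and $K_1:=K(A[4])$ if $p=3$. Over $K_1$, the variety $A$ is semistable by Raynaud's criterion. All its endomorphisms are defined over $K_1$ by [Si], and hence so are all its abelian subvarieties.

Let $h_{\min}(A)$ be the least Faltings height of a non-zero abelian variety over $K_1$ which is $K_1$-isogenous to an abelian subvariety of $A$. These heights are positive integer multiples of $1/[K_1:K]$. Thus
$$h_{\min}(A)\ge4^{-4g^2}.\tag{4}$$

**Proposition 7.2** *Let $A_1$ be a non-zero quotient of $A$ by a closed subgroup scheme defined over $K^s$. Then $h(A_1)\ge h_{\min}(A)/g$.*

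**Proof:** There is an isogeny from $A_1$ to an abelian subvariety $A_0$ of $A$, defined over a finite Galois extension $K'/K_1$. The Weil restriction $P$ of $A_1$ to $K_1$ becomes the product of the conjugates $A_1^\sigma$ over $K'$. The sum of the conjugate isogenies is a surjection $P\to A_0$ defined over $K_1$.

Let $P'$ be the quotient of $P$ by the largest abelian subvariety in the kernel. It is defined over $K_1$ and is $K_1$-isogenous to $A_0$. Since $P\to P'$ is smooth, $\operatorname{Lie}P'$ is spanned by the images of the spaces $\operatorname{Lie}A_1^\sigma$. By Lemma 3.1, it is spanned by vectors of height at most $h(A_1)$. Now (1) gives
$$h_{\min}(A)\le h(P')\le g\,h(A_1).\qquad\square$$

The following passage from a single equation to a system of equations is adapted from Amoroso and Viada [AV].

**Lemma 7.3** *Let $M$ be a very ample symmetric line bundle on an abelian variety. Let $X$ be a subvariety contained in a member of $|M|$, and let $n\ge2gn_0$. Then there are $0\le j\le g-1$ and a subvariety $Y\supset X$ with the following properties, where $M':=M^{n^j}$:*

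(a) *$Y$ is incompletely defined by $M'$, and $X$ is $n$-dense in $Y$ with respect to $M'$. In particular, every member of $|M|$ containing $X$ contains $Y$.*

(b) *If $X$ is separably generating, then so is $Y$.*

(c) *If the abelian variety, $M$ and $X$ are defined over $K^s$, then so is $Y$.*

**Proof:** Let $Z_j$ be the zero scheme of all sections of $M^{n^j}$ vanishing on $X$. Let $d_j$ be the largest dimension of a component of $Z_j$ containing $X$. Since $g-1\ge d_0\ge d_1\ge\dots\ge0$, we have $d_j=d_{j+1}$ for some $j\le g-1$. A component $Y\supset X$ of $Z_{j+1}$ of this dimension is also a component of $Z_j$. This gives (a).

By Corollary A.3(a) and 4.3, applied to $M'$, the subvariety $X$ meets the smooth locus of $Y$. This gives (b).

In (c), the scheme $Z_{j+1}$ is defined over $K^s$. By Corollary A.3(a), it is reduced over $\overline K$ at the generic point of $Y$. Since $\overline K/K^s$ is purely inseparable, $Y$ corresponds to a component of $Z_{j+1}$ over $K^s$. This component, with its reduced structure, is geometrically reduced, so its base change is $Y$. $\square$

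**Theorem 7.4** *Let $A'$ be a quotient of $A$ over $K^s$, and let $M$ be an ample symmetric line bundle on $A'$ over $K^s$. Let $X\subset A'$ be separably generating, defined over $K^s$ and contained in a member of $|M|$. Then, for every $a\in A'$, the set*
$$\{x\in X\mid\hat h_M(x-a)\le c(g)\,p^{-g^2}h_{\min}(A)\}$$
*lies in a member of $|M^m|$ not containing $X$, where $m\le C(g)p^{g^2}$.*

**Proof:** Replacing $M$ by $M^3$, we may assume that $M$ is very ample. Let $b=C(g)p^g\geq1$ be the degree factor in Theorem 1.2. We apply Lemma 7.3 with $n:=\lceil6gn_0b\rceil$.

The resulting $Y$ is different from $A'$, separably generating and defined over $K^s$. Its stabilizer $G$ is therefore defined over $K^s$, and $A'/G\ne0$. By Proposition 7.2, $h(A'/G)\ge h_{\min}(A)/g$.

We have $\hat h_{M'}\le n^{g-1}\hat h_M$. Hence Theorem 1.2, applied to $Y$ and $M'$, shows that our set lies in some $W\subset Y$ of pure codimension $1$ with $\deg_{M'}W\le b\deg_{M'}Y$. By Corollary A.3(b), a section of $(M')^n$ vanishes on $W$ but not on $Y$. It does not vanish identically on $X$, since $X$ is $n$-dense in $Y$. $\square$

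**Lemma 7.5** *For every subvariety $X\subset A$, there are a homomorphism $\psi:A'\to A$ with finite kernel and a separably generating subvariety $X'\subset A'$ which $\psi$ maps birationally onto a translate of $X$. If $X$ is smooth and defined over $K^s$, then these data can be defined over $K^s$.*

**Proof:** Let $\alpha:X\dashrightarrow\operatorname{Alb}(X)$ be the universal rational map to an abelian variety. Pull-back by $\alpha$ is injective on invariant $1$-forms (Igusa and Serre, see [Se]). Up to translation, the inclusion of $X$ is $u\circ\alpha$ for a homomorphism $u$.

Let $A'$ be the quotient of $\operatorname{Alb}(X)$ by the largest abelian subvariety in $\ker u$, and let $X'$ be the closure of the image of $X$. The quotient map is smooth, so $X'$ is separably generating. If $X$ is smooth over $K^s$, then its Albanese morphism is defined over $K^s$. So is every abelian subvariety of $\operatorname{Alb}(X)$, by Chow's theorem. $\square$

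**Proof of Theorem 1.1:** Put $M:=L^{\omega_L(X)}$. If $X$ is separably generating, then we apply Theorem 7.4 and (4).

If $X$ is smooth, then we use Lemma 7.5. Here $\psi$ is an isogeny, since $X$ is not contained in a proper coset. Hence $A'$ is a quotient of $A$ over $K^s$. The subvariety $X'$ lies in a divisor algebraically equivalent to $\psi^*M$, and hence in a member of $|\psi^*M^2|$. We apply Theorem 7.4 to $X'$, choosing $a$ to compensate for the translation. $\square$

## 8 Complements

**Corollary 8.1** *Let $A$, $L$ and $X$ be as in Theorem 1.1, except that $X$ is only assumed to be defined over $(K^s)^{1/q}$. Then*
$$\mu_L(X)\ge\frac{c(g)\,p^{-g^2}}{q\,\omega_L(X)}\qquad\text{and}\qquad\mu_L(X)\ge\frac{c(g)\,p^{-g^2}}{q\,(\deg_LX)^{1/\operatorname{codim}X}}.$$

**Proof:** We apply Theorem 1.1 over $K^{1/q}$, which multiplies all heights by $q$. Proposition A.2(a) for $L^3$ and Riemann–Roch give $\omega_L(X)\le C(g)(\deg_LX)^{1/\operatorname{codim}X}$. $\square$

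**Example 8.2** Let $g\ge2$, let $L$ be very ample, and let $D\in|L|$ be smooth and defined over $K$. For $N$ prime to $p$, the smooth ample divisor $[N]^{-1}(D)$ has $\omega_L=N^2$ and essential minimum $\mu_L(D)/N^2$. Hence the dependence on $\omega_L(X)$ in Theorem 1.1 is optimal.

Now let $V:A\to A^{(1/q)}$ be the Verschiebung, and put $X_q:=V^{-1}(D^{(1/q)})$. This is a smooth ample divisor defined over $K^{1/q}$. Since $V^*L^{(1/q)}$ is numerically equivalent to $L^q$, we find
$$\omega_L(X_q)\le2q,\qquad\mu_L(X_q)=\mu_L(D)/q^2.$$
Thus $\mu_L(X_q)\,\omega_L(X_q)\to0$. The literal analogue of the number field conjecture is therefore false over $\overline K$, and the factor $q$ in Corollary 8.1 is optimal.

**Proof of Theorem 1.3:** We follow the induction of [AV]. We may assume that $Z\ne A$ and, after passing to $M^3$, that $M$ is very ample. Let $b$ and $n$ be as in the proof of Theorem 7.4, and put $m:=n^g$.

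We claim that every subvariety $X\subset Z$ has one of the following properties:

(i) $X$ lies in a coset contained in $Z$;

(ii) some section of $M^m$ vanishes on the torsion points of $X$ but not on $X$.

Choose $Y\subset Z$ and $M'$ by Lemma 7.3. If $Y$ is a coset, then (i) holds. Otherwise, choose $\psi:A'\to A$ and $Y'$ for $Y$ by Lemma 7.5. Then $Y'\ne A'$. As $A$ has no isotrivial factor, the quotient of $A'$ by the stabilizer of $Y'$ has positive height.

Since $\psi$ is finite, A.1 shows that $Y'$ is incompletely defined by $\psi^*(M')^3$. The points of $Y'$ corresponding to torsion points of $Y$ differ by torsion points. We apply Theorem 1.2 and push forward to $Y$. The torsion points of $Y$ then lie in a set $W$ of pure codimension $1$ with $\deg_{M'}W\le3b\deg_{M'}Y$. Now (ii) follows from Corollary A.3(b) and the $n$-density of $X$.

By descending induction on $e$, we cover the torsion points of $Z$ by two finite families. The first consists of torsion cosets in $Z$ of dimension greater than $e$. The second consists of $e$-dimensional subvarieties of total degree at most $m^{g-e}\deg_MA$. For $e=g$, we take only $A$. A member $X$ of the second family is treated as follows.

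- If $X$ has no torsion point, then we discard it.
- If $X\not\subset Z$, then we cut it by an equation of $Z$ not vanishing on $X$. In case (ii), we cut it by the given section. The components form the next second family, and Bézout's theorem gives the degree bound.
- Otherwise $X$ lies in a torsion coset $T\subset Z$. If $X=T$, then we move it to the first family. If not, then $\dim T>e$. Since torsion points are dense in $T$, the first family already covers $T$, and we discard $X$.

At $e=-1$, only torsion cosets remain. Their total degree is at most $(g+1)m^g\deg_MA$. $\square$

## A Linear systems and Hilbert functions

Here $A$ is any abelian variety of dimension at most $g$ over $\overline K$.

**A.1** An ample line bundle on $A$ has a non-zero section and no higher cohomology, and its cube is very ample. A product of two ample line bundles has no base points, by the theorem of the square. Consequently, if $Y$ is incompletely defined by $M$ and if $M'\otimes M^{-1}$ is numerically a sum of two ample classes, then $Y$ is incompletely defined by $M'$.

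In A.2 and A.3, $M$ is very ample and $Y$ is a $d$-dimensional subvariety incompletely defined by $M$. Let $(\mathcal O,\mathfrak m)$ be the local ring of $A$ at the generic point $\zeta$ of $Y$, where we trivialize $M$. For an ideal $\mathfrak q$ with $\mathfrak m^2\subset\mathfrak q\subset\mathfrak m$, let $\chi(\mathfrak q,n)$ be the rank of $H^0(A,M^n)\to\mathcal O/\mathfrak q$. The following bounds are variants of those of Chardin [Ch] and Chardin–Philippon [CP].

**Proposition A.2**

(a) *If $W\subset A$ is closed, reduced and of pure dimension $e$, then $h^0(W,M^n)\le\binom{n+e}{e}\deg_MW$ for $n\ge0$.*

(b) *For $n\ge2g+1$, we have $\chi(\mathfrak q,n)\ge\operatorname{length}(\mathcal O/\mathfrak q)\binom{n-2g-1+d}{d}\deg_MY$.*

**Proof:** Claim (a) is clear for $e=0$. For $e>0$, a general hyperplane section $W'$ is reduced, and
$$h^0(W,M^n)\le h^0(W,M^{n-1})+h^0(W',M^n).$$
As $h^0(W,M^{-1})=0$, the claim follows by induction.

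For (b), let $r$ be the codimension of $Y$. Choose sections $f_1,\dots,f_r$ of $M$ which form a system of parameters of $\mathcal O$, and sections $x_0,\dots,x_d$ of $M$ without common zero on $Y$. Over $F:=\overline K(t_1,\dots,t_d)$, consider the $\dim A$ sections $f_i^2$ and $x_j-t_jx_0$ on $A_F$. The point $\zeta$ gives an isolated point of their zero scheme. Its local ring is $R:=\mathcal O/(f_1^2,\dots,f_r^2)$, and its residue field has degree $\deg_MY$ over $F$.

Twist the Koszul complex of these sections by $M^{2g+1}$. Its terms have no higher cohomology, so its hypercohomology in degree $0$ is a quotient of $H^0(A_F,M^{2g+1})$. At the isolated point, the sections form a regular sequence, so this point contributes $R$ as a direct summand. Hence $H^0(A,M^{2g+1})$ spans $R$, and also its quotient $\mathcal O/\mathfrak q$, over $F$.

Choose $\operatorname{length}(\mathcal O/\mathfrak q)\deg_MY$ sections which give an $F$-basis of $\mathcal O/\mathfrak q$. Their products with the monomials of degree $n-2g-1$ in $x_0,\dots,x_d$ are linearly independent over $\overline K$ in $\mathcal O/\mathfrak q$. $\square$

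**Corollary A.3**

(a) *If $n\ge n_0$ and $\mathfrak q$ has colength $2$, then $\chi(\mathfrak q,n)\ge\frac32\chi(\mathfrak m,n)$. In particular, the sections of $M^n$ vanishing on $Y$ generate $\mathfrak m$.*

(b) *Let $W\subset Y$ be closed of pure codimension $1$ with $\deg_MW\le b\deg_MY$, where $b\ge1$. For $n\ge n_0b$, some section of $M^n$ vanishes on $W$ but not on $Y$.*

**Proof:** For $n\ge n_0$, we have $\binom{n-2g-1+d}{d}\ge\frac34\binom{n+d}{d}$. For $n\ge n_0b$, the right hand side exceeds $b\binom{n+d-1}{d-1}$. Both claims now follow from Proposition A.2. $\square$

**A.4** Let $\Phi:A\to A'$ be a surjective homomorphism, and let $M$ be ample on $A$. Let $A_0$ be the largest abelian subvariety in $\ker\Phi$, and let $P$ be its complement with respect to $M$. Then $\Phi|_P$ is an isogeny. We define a rational ample class $\lambda$ on $A'$ by $(\Phi|_P)^*\lambda=M|_P$.

The pull-back of $M-\Phi^*\lambda$ to $A_0\times P$ is numerically the pull-back of $M|_{A_0}$. Hence $M-\Phi^*\lambda$ is nef. Replacing $M$ by $[N]^*M$ replaces $\lambda$ by $N^2\lambda$.

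**Lemma A.5** *Let $Y\subset A'$ be a subvariety. Assume that, near some point $y\in\Phi^{-1}(Y)$, the sections of $M$ vanishing on the scheme $\Phi^{-1}(Y)$ have no common zero outside $\Phi^{-1}(Y)$. If $M'$ is very ample on $A'$ and $M'-\lambda$ is ample, then $Y$ is incompletely defined by $(M')^{g+1}$.*

**Proof:** The restriction $\pi:y+P\to A'$ of $\Phi$ is finite and flat. Put $\mathcal F:=\pi_*(M|_{y+P})$. Both canonical bundles are trivial, so duality gives $\mathcal F^\vee\cong\pi_*(M^{-1}|_{y+P})$. Hence $\mathcal F^\vee\otimes(M')^j$ has no higher cohomology for $j\ge1$. By Castelnuovo–Mumford regularity, $\mathcal F^\vee\otimes(M')^{g+1}$ is globally generated.

A section $f$ of $M$ vanishing on $\Phi^{-1}(Y)$ gives a section of $\mathcal F$ vanishing on $Y$. Pairing it with the sections of $\mathcal F^\vee\otimes(M')^{g+1}$, we obtain sections of $(M')^{g+1}$ vanishing on $Y$. If all of these vanish at $z$, then $f$ vanishes on $\pi^{-1}(z)$. We let $f$ vary. Since $\pi$ is open, the common zero set of the resulting sections agrees with $Y$ near $\pi(y)$. $\square$

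## References

[AD] F. Amoroso, S. David: Minoration de la hauteur normalisée dans un tore. J. Inst. Math. Jussieu 2 (2003).

[AV] F. Amoroso, E. Viada: Small points on subvarieties of a torus. Duke Math. J. 150 (2009).

[BL] S. Bosch, W. Lütkebohmert: Degenerating abelian varieties. Topology 30 (1991).

[Bo] J.-B. Bost: Algebraic leaves of algebraic foliations over number fields. Publ. Math. IHES 93 (2001).

[CGHX] S. Cantat, Z. Gao, P. Habegger, J. Xie: The geometric Bogomolov conjecture. Duke Math. J. 170 (2021).

[Ch] M. Chardin: Une majoration de la fonction de Hilbert et ses conséquences pour l'interpolation algébrique. Bull. Soc. Math. France 117 (1989).

[CP] M. Chardin, P. Philippon: Régularité et interpolation. J. Algebraic Geom. 8 (1999).

[DP] S. David, P. Philippon: Minorations des hauteurs normalisées des sous-variétés de variétés abéliennes. Contemp. Math. 210 (1998).

[Ga] A. Galateau: Une minoration du minimum essentiel sur les variétés abéliennes. Comment. Math. Helv. 85 (2010).

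[GM] A. Galateau, C. Martínez: A bound for the torsion on subvarieties of abelian varieties. arXiv:1710.04577.

[GGK] Z. Gao, T. Ge, L. Kühne: The uniform Mordell–Lang conjecture. arXiv:2105.15085.

[GH] Z. Gao, P. Habegger: Heights in families of abelian varieties and the geometric Bogomolov conjecture. Ann. of Math. 189 (2019).

[Gu1] W. Gubler: Tropical varieties for non-archimedean analytic spaces. Invent. Math. 169 (2007).

[Gu2] W. Gubler: The Bogomolov conjecture for totally degenerate abelian varieties. Invent. Math. 169 (2007).

[Gu3] W. Gubler: Non-archimedean canonical measures on abelian varieties. Compos. Math. 146 (2010).

[LLY] A. Lin, F. Lu, J. W. Yap: Uniform height gaps in arbitrary characteristics. arXiv:2610.11905.

[LSW] N. Looper, J. Silverman, R. Wilms: A uniform quantitative Manin–Mumford theorem for curves over function fields. arXiv:2101.11593.

[MB] L. Moret-Bailly: Pinceaux de variétés abéliennes. Astérisque 129 (1985).

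[Pa] Z. Patakfalvi: Semi-positivity in positive characteristics. Ann. Sci. Éc. Norm. Supér. 47 (2014).

[RT] D. Roy, J. L. Thunder: An absolute Siegel's lemma. J. Reine Angew. Math. 476 (1996); addendum and erratum, 508 (1999).

[Se] J.-P. Serre: Morphismes universels et variété d'Albanese. Séminaire Chevalley 4, exposé 10 (1958–59).

[Si] A. Silverberg: Fields of definition for homomorphisms of abelian varieties. J. Pure Appl. Algebra 77 (1992).

[XY] J. Xie, X. Yuan: Geometric Bogomolov conjecture in arbitrary characteristics. Invent. Math. 229 (2022).

[Ya] K. Yamaki: Trace of abelian varieties over function fields and the geometric Bogomolov conjecture. J. Reine Angew. Math. 741 (2018).
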